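\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{cite}
\usepackage{amsmath,amsthm,amssymb}

\title{\textbf{Spaces of maps from spheres to real algebraic homogeneous spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MGL}{\mathrm{MGL}}

\begin{document}
\maketitle

\paragraph{Abstract.} Let $Y$ be a homogeneous space for a linear real algebraic group. Bochnak and Kucharz conjectured that every continuous map from the unit sphere $\Sp^m$ to $Y$ is homotopic to a regular map. We prove this up to a factor of $2$, for all $Y$ and all $m\geq 2$: twice any element of $\pi_m(Y)$ has a regular representative, and whether an element has one depends only on its class modulo $2$. For homogeneous spaces of complex linear groups, in particular for all complex flag varieties, we prove the conjecture in full. In that case the space of regular maps from $\Sp^m$ to $Y$ is weakly homotopy equivalent to the space of continuous maps.

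\section{Introduction}

We work with real algebraic varieties and regular maps as defined in \cite{BCR}. Thus a variety may be taken to be an algebraic subset of some $\R^n$, and a map on it is \emph{regular} if its components are quotients of polynomials with nowhere vanishing denominators. The same definition applies to maps on the closed unit ball $\B^k\subset\R^k$, whose boundary is the unit sphere $\Sp^{k-1}$. Topological terms refer to the Euclidean topology. We write $\Reg(X,Y)\subset\C(X,Y)$ for the spaces of regular and continuous maps, with the compact-open topology.

Complex varieties are quasi-projective and are identified with their sets of complex points. Each of them is also a real algebraic variety. The word \emph{regular} always refers to this real structure, and the word \emph{morphism} to the complex one.

\begin{definition}
A \emph{homogeneous space} is a real algebraic variety $Y$ with a transitive regular action of a linear real algebraic group. It is called \emph{complex} if it is the quotient of a linear complex algebraic group by an algebraic subgroup. An element of $\pi_m(Y,y_0)$ is called \emph{algebraic} if it is represented by a regular map $\Sp^m\to Y$.
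\end{definition}

Bochnak and Kucharz \cite[Theorem 1.1]{BK} showed that a $\C^\infty$ map from a nonsingular variety to a homogeneous space $Y$ is a $\C^\infty$ limit of regular maps as soon as it is homotopic to a regular map. They conjectured \cite[Section 1]{BK} that $\Reg(\Sp^m,Y)$ is always dense in $\C^\infty(\Sp^m,Y)$. Equivalently, all elements of all homotopy groups of $Y$ should be algebraic.

This is known for $m=1$ \cite{BW}, for Grassmannians (see \cite{BK}), for orthogonal and unitary groups \cite{Ba1}, and for $Y=\Sp^n$ in special cases such as $n\in\{1,2,3,4,7\}$ or $m-n\leq5$ (see \cite{Ba1,Ku}). For spheres and other nonsingular retract rational targets, the algebraic classes form a subgroup containing all Whitehead products \cite{Ba1,Ba4}. Asok, Bachmann and Hopkins \cite{ABH} have announced that all homotopy classes of maps between complex affine quadrics contain morphisms; such morphisms need not preserve the real spheres.

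The main theorem of this paper places no restriction on the homogeneous space.

\begin{theorem}\label{main}
Let $Y$ be a homogeneous space, $y_0\in Y$, and $m\geq2$. If $\beta\in\pi_m(Y,y_0)$ is algebraic, then $\beta+2\alpha$ is algebraic for every $\alpha\in\pi_m(Y,y_0)$. In particular, all elements of $2\pi_m(Y,y_0)$, and hence all elements of odd order, are algebraic.
\end{theorem}

We do not remove the factor $2$ in general, so the conjecture is not proved here in full. We do remove it for complex targets.

\begin{theorem}\label{complex}
If $Y$ is a complex homogeneous space and $m\geq 2$, then every element of $\pi_m(Y,y_0)$ is algebraic.
\end{theorem}

These two results concern the path components of $\Reg(\Sp^m,Y)$. Kucharz \cite[Theorem 1.2]{Ku} determined the higher homotopy groups of $\Reg(X,Y)$ for uniformly retract rational $Y$. Homogeneous spaces need not be retract rational, but his conclusion holds for them too.

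\begin{theorem}\label{higher}
Let $X$ be a compact real algebraic variety and $Y$ a homogeneous space. Then the inclusion $\Reg(X,Y)\hookrightarrow\C(X,Y)$ is injective on $\pi_0$ and bijective on $\pi_k$ for all $k\geq1$ and all base points.
\end{theorem}

Together with \cite[Theorem 1.1]{BK} and the known case $m=1$, this gives the following.

\begin{corollary}\label{cor}
Let $Y$ be a homogeneous space and $m\geq1$. Assume that $Y$ is complex, or that $\pi_m(Y)$ is finite of odd order. Then
$$\Reg(\Sp^m,Y)\hookrightarrow\C(\Sp^m,Y)$$
is a weak homotopy equivalence, and $\Reg(\Sp^m,Y)$ is dense in $\C^\infty(\Sp^m,Y)$.
\end{corollary}

\begin{example}
We list some special cases.
\begin{enumerate}
\item[(1)] (\textbf{Flag varieties}). Corollary \ref{cor} applies, for all $m$, to every complex flag variety $G/P$, classical or exceptional.
\item[(2)] (\textbf{Complex groups and their quotients}). It applies, for all $m$, to every linear complex algebraic group $H\subset GL(n,\CC)$ and to $GL(n,\CC)/H$.
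\item[(3)] (\textbf{Unit spheres}). For all $m,n\geq2$, the quotient of $\pi_m(\Sp^n)$ by its subgroup of algebraic classes is an elementary abelian $2$-group. For instance, $\pi_{n+13}(\Sp^n)\cong\Z/3$ for $n\geq15$, so regular maps $\Sp^{n+13}\to\Sp^n$ are dense.
\end{enumerate}
\end{example}

Homogeneity cannot be replaced by rationality in Theorems \ref{main} and \ref{complex}.

\begin{example}
Let $Y$ be the blow-up of $\PP^3(\CC)$ along a nonsingular curve of positive genus. It is simply connected, so $\pi_3(Y)$ maps onto the nonzero free group $H_3(Y;\Z)$. A regular map $\Sp^3\to Y$ extends to a morphism on a Zariski open subset $U$ of the projective quadric $\overline Q$ containing $\Sp^3$. The image of $H^3(Y;\mathbb{Q})$ in $H^3(U;\mathbb{Q})$ has weight $3$, so by \cite{De} it comes from $H^3(\overline Q;\mathbb{Q})=0$. Hence $\pi_3(Y)$ has elements with no algebraic nonzero multiple.
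\end{example}

In Section \ref{s2} we show that maps from spheres to certain complex cellular varieties are homotopic to regular maps. To do so we apply Banecki's approximation theorems to a Hilbert scheme of points, whose homotopy groups are obtained from the work of Elmanto, Hoyois, Khan, Sosnilo and Yakerson. In Section \ref{s3} we apply this to moduli of principal bundles on $\PP^1$ and obtain families of loops that are Laurent polynomials in the loop variable $z$. In Section \ref{s4} we substitute for $z$ a complex coordinate $a$ of the sphere when $Y$ is complex, and the function $a/\bar a$ in general. The second substitution is the source of the factor $2$.

\section{Maps from spheres to cellular varieties}\label{s2}

We need two results from the literature. By \cite{Ba3}, a nonsingular rational variety is uniformly retract rational. Therefore the relative Stone--Weierstrass theorem \cite[Theorem 1.3]{Ba2}, quoted in \cite[Theorem 2.3]{Ku}, has the following special case.

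\begin{theorem}[see \cite{Ba2,Ba3}]\label{ban}
Let $V$ be a nonsingular rational complex variety.
\begin{enumerate}
\item[(i)] A continuous map $\Sp^k\to V$ that is homotopic to a regular map is a uniform limit of regular maps.
\item[(ii)] A continuous map $\B^k\to V$ that is regular on $\Sp^{k-1}$ is a uniform limit of regular maps with the same restriction to $\Sp^{k-1}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[see \cite{KV}]\label{kv}
The Chow groups of a nonsingular complex projective variety $X$ are generated by classes $p_*(D_1\cdots D_s)$, where $p:P\to X$ is a flat morphism from a nonsingular projective variety and the $D_i$ are divisors on $P$.
\end{theorem}

\begin{definition}
A nonsingular connected complex variety $V$ is \emph{cellular} if it has a finite filtration by Zariski closed subsets whose successive differences are affine spaces. An \emph{affine model} of $V$ is an affine variety $M$ that is a torsor under a vector bundle on $V$.
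\end{definition}

Affine models exist by Jouanolou's trick. The projection $M\to V$ is a homotopy equivalence, and every morphism from an affine scheme to $V$ lifts to $M$. Both $V$ and $M$ contain an affine space as a dense open subset, so they are rational and simply connected. If the cells of $V$ have codimensions $n_i$, the Thom isomorphism gives for complex bordism
\begin{equation}\label{mu}
\MU_k(M)=\MU_k(V)\cong\bigoplus_i\MU_{k-2n_i}.
\end{equation}
This group is free of finite rank, and it is zero for odd $k$.

The aim of this section is to prove the following.

\begin{theorem}\label{cell}
Let $V$ be a cellular variety with affine model $M$, and let $k\geq1$. Assume that $\MU_k(V)$ is generated by classes of morphisms $W\to V$ with $W$ nonsingular and projective. Then every continuous map $\Sp^k\to M$ is homotopic to a regular map.
\end{theorem}

We fix some notation. For a sphere or a ball $X$, let $A(X)$ be the ring of complex-valued regular functions on $X$. Embed $M$ as a closed subvariety of $\CC^n$. Since $M$ is rational, there are a polynomial $h$, not identically zero on $M$, and a morphism
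$$\rho=R/h^e:\{y\in\CC^n: h(y)\neq0\}\to M$$
that is the identity on $M\cap\{h\neq0\}$. Here $R$ is a polynomial map and $e\geq1$. Choose $y_0\in M$ with $h(y_0)\neq0$.

For $d\geq1$ and $N\geq2$, let $H_{d,N}$ be the scheme of pairs $(Z,g)$, where $Z\subset\CC^N$ is a local complete intersection of length $d$ and $g:Z\to M$ is a morphism. It is an open subscheme of the Hilbert scheme of $\CC^N\times M$. There are commuting \emph{stabilization maps}
$$H_{d,N}\to H_{d,N+1},\qquad H_{d,N}\to H_{d+1,N+1}.$$
The first replaces $Z$ by $Z\times\{0\}$. The second replaces $Z$ by $(\{0\}\times Z)\sqcup\{(1,0,\dots,0)\}$ and sends the new point to $y_0$.

\begin{lemma}\label{hilb}
The variety $H_{d,N}$ is nonsingular, rational and simply connected. The total space $\mathcal Z$ of its universal family is nonsingular.
\end{lemma}
\begin{proof}
Finite local complete intersections are unobstructed and smoothable, and the map $(Z,g)\mapsto Z$ is smooth because $M$ is nonsingular. So $H_{d,N}$ is nonsingular and the locus $H^\circ$ of reduced $Z$ is dense. Near any of its points, $Z$ is defined by $N$ equations whose values at that point can be deformed independently. Hence $\mathcal Z$ is nonsingular.

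The locus $H^\circ$ is open in the $d$th symmetric power of $\CC^N\times M$, which is rational by \cite{Ma}. Its fundamental group is the symmetric group on $d$ letters, and this group maps onto $\pi_1(H_{d,N})$. A transposition is represented by a loop in which two points move as $(\pm\sqrt t,0,\dots,0)$, $|t|=1$, the other points are fixed, and $g$ is constant. This loop extends over the disc $|t|\leq1$.
\end{proof}

Let $\Pi_k$ be the colimit of the groups $\pi_k(H_{d,N})$ under the stabilization maps.

\begin{lemma}\label{rank}
For $k\geq1$, the group $\Pi_k$ is abstractly isomorphic to $\MU_k(M)$.
\end{lemma}
\begin{proof}
We use motivic homotopy theory over $\CC$. Write $T$ for the pointed space $\PP^1$ and $|\cdot|$ for complex realization, which preserves colimits and finite products. Let $\mathcal F=\coprod_d\mathcal F_d$ be the stack of finite flat local complete intersections with a morphism to $M$, graded by the degree. It is a commutative monoid under disjoint union. The following facts are known.
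\begin{enumerate}
\item[(a)] The forgetful map $\operatorname{colim}_NH_{d,N}\to\mathcal F_d$ is a motivic equivalence \cite[\S3.5]{E2}. The group completion of $\mathcal F$ in motivic spaces is $\Omega^\infty_T(\MGL\wedge M_+)$ \cite[\S4.1]{E2}.
\item[(b)] On very effective spectra, $\Omega_T^\infty$ preserves sifted colimits \cite[\S3.5]{E1}.
\item[(c)] The $q$th slice of $\MGL$ is $T^q\wedge H\Z\otimes\MU_{2q}$, and the $q$th term of its slice filtration is the smash product of $T^q$ with a very effective spectrum \cite{Ho,Sp,SO}.
\item[(d)] The space $|\Omega_T^\infty(T^q\wedge H\Z)|$ is a $K(\Z,2q)$ \cite{Vo}.
\end{enumerate}

By (b), the functor $\Phi(E)=|\Omega^\infty_TE|$ from very effective spectra to connective spectra preserves all colimits. Apply it to the slice filtration of $T^l\wedge\MGL$, where $l\geq0$. By (c), the $q$th term becomes $q$-connective. By (c) and (d), the $q$th quotient has a single homotopy group $\MU_{2q-2l}$, in degree $2q$. Thus
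$$\pi_k\Phi(T^l\wedge\MGL)\cong\MU_{k-2l}.$$
By homotopy purity, $\MGL\wedge M_+\simeq\MGL\wedge V_+$ is an iterated extension of the spectra $T^{n_i}\wedge\MGL$. All the groups involved are free and lie in even degrees, so \eqref{mu} gives $\pi_k\Phi(\MGL\wedge M_+)\cong\MU_k(M)$.

By (a), $\Phi(\MGL\wedge M_+)$ is the group completion of $\coprod_d|\mathcal F_d|$, and $|\mathcal F_d|$ is the homotopy colimit over $N$ of the spaces $H_{d,N}$. By the group completion theorem \cite{MS}, the map from $\operatorname{hocolim}_d|\mathcal F_d|$ to a component of the group completion is a homology equivalence. Its source is simply connected by Lemma \ref{hilb} and its target is an $H$-space. It is therefore a weak equivalence.
\end{proof}

For a continuous map $f:\Sp^k\to M$, let $\widehat f:\Sp^k\to H_{1,2}=\CC^2\times M$ be the map $(0,f)$. The next lemma recovers a regular map to $M$ from a regular map to the Hilbert scheme. Rescaling by a power of $h$ to cancel poles is a standard device in the theory of algebraic sprays; compare \cite{Ba2,Ba3}.

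\begin{lemma}\label{trace}
Let $k\geq1$ and let $f:\Sp^k\to M$ be a continuous map that takes the value $y_0$. If some stabilization of $\widehat f$ is a uniform limit of regular maps, then so is $f$.
\end{lemma}
\begin{proof}
For $y\in M$ and $w\in\CC^n$, Taylor expansion gives
$$h(y+h(y)^ew)=h(y)(1+c(y,w)),\qquad R(y+h(y)^ew)=h(y)^e(y+c'(y,w)),$$
where $c$ and $c'$ are polynomial and vanish for $w=0$. Hence $\rho(y+h(y)^ew)$ extends to the morphism
$$\sigma(y,w)=\frac{y+c'(y,w)}{(1+c(y,w))^e}$$
from a Zariski neighborhood of $M\times\{0\}$ in $M\times\CC^n$ to $M$, and $\sigma(y,0)=y$.

Let $\varphi:\Sp^k\to H_{d,N}$ be a regular map close to the stabilization of $\widehat f$. Then $\varphi(x)$ consists of $d$ distinct points of $\CC^N$ and their images $g_0(x),\dots,g_{d-1}(x)\in M$, all real analytic in $x$. The $d$ points are nearly constant, $g_0$ is close to $f$, and the other $g_j$ are close to $y_0$. In particular, $h(g_0)$ is not identically zero and $h(g_j)$ has no zeros for $j\geq1$. Choose a linear form on $\CC^N$ whose values $t_0(x),\dots,t_{d-1}(x)$ at the $d$ points are always distinct.

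Put $A=A(\Sp^k)$. Let $B\subset\C(\Sp^k,\CC)^d$ be the $A$-algebra generated by $(t_j)$ and the coordinates of $(g_j)$. For $u=(u_j)\in B$, the polynomial $\prod_j(\xi-u_j)$ has coefficients in $A$, since it is the characteristic polynomial of a multiplication operator on the universal family, pulled back by $\varphi$. Consequently $\sum_ju_j\in A$, the tuple $(\prod_{i\neq j}u_i)_j$ lies in $B$, and $u$ is invertible in $B$ if no $u_j$ has a zero. By Lagrange interpolation in $(t_j)$ and the Weierstrass theorem, $B$ is dense in $\C(\Sp^k,\CC)^d$.

Define $p,q\in B$ by $p_j=h(g_j)^e$ and $q_j=\prod_{i\neq j}p_i$. Choose $u,v\in B$ close to
$$(0,1/p_1,\dots,1/p_{d-1})\quad\text{and}\quad(1/q_0,0,\dots,0),$$
respectively. After dividing both by $pu+qv$, which is close to $1$, we have $pu+qv=1$. The map $\Theta=\sum_jq_jv_jg_j$ has components in $A$, and
$$\Theta=g_0+h(g_0)^ew,\qquad w=-u_0g_0+\sum_{j\geq1}v_jg_j\prod_{i\neq0,j}p_i.$$
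Here $w$ is real analytic and as small as we wish. So $F=\sigma(g_0,w)$ is a real analytic map to $M$, close to $f$, and it satisfies
$$h(\Theta)^eF=R(\Theta),\qquad h(\Theta)\not\equiv0.$$
At each point of $\Sp^k$, the ring of complex-valued analytic germs is a domain that is faithfully flat over the local ring of $A$. Therefore $F$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cell}]
The proof has three steps.
\medskip

\noindent\emph{Step 1.} We construct a homomorphism $b:\Pi_k\to\MU_k(M)$.

Let $\pi:\mathcal Z\to H_{d,N}$ and $g:\mathcal Z\to M$ be the universal maps. As $\pi$ is a proper holomorphic map between manifolds of equal dimension, transverse fibre product defines a transfer $\pi^!$ in complex bordism. For $\varphi:\Sp^k\to H_{d,N}$, set
$$b(\varphi)=g_*\pi^!\varphi_*[\Sp^k],$$
where $\Sp^k$ has its bounding stable framing. This is a homomorphism on $\pi_k(H_{d,N})$.

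Suppose that a morphism from a nonsingular variety $U$ to $H_{d,N}$ induces a family with nonsingular total space. Then it is transverse to $\pi$, and for maps factoring through $U$ we may compute $b$ from the induced family. It follows that $b$ is additive under disjoint union of families. It is also unchanged by stabilization, since a constant point contributes the class of the constant map on $\Sp^k$, which is zero. Thus $b$ is defined on $\Pi_k$.
\medskip

\noindent\emph{Step 2.} Every element of $\MU_k(M)$ equals $b(\varphi)$ for a regular map $\varphi$.

The elements of this form make up a subgroup $I$: we can take disjoint unions, and we can compose with a reflection of $\Sp^k$. We may assume that $k=2j$. Let $\omega:W\to V$ be a morphism, with $W$ nonsingular and projective of dimension $j$. We must show that $[W,\omega]\in I$.

Let $Q=\{z_0^2+\dots+z_k^2=1\}\subset\CC^{k+1}$ and let $\overline Q$ be its projective closure. Consider a flat morphism $p:P\to\overline Q$, with $P$ nonsingular and projective of dimension $j+s$, and line bundles $\mathcal L_1,\dots,\mathcal L_s$ on $P$. The induced map $p':P\times W\to\overline Q$ has fibres of dimension $s$. Choose a very ample line bundle $\mathcal A$ on $P\times W$, and for $l\in\Z$ put
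$$\theta(l)=(\omega\circ\mathrm{pr}_W)_*\Big(\prod_{i=1}^sc_1(\mathcal L_i\otimes\mathcal A^l)\cap (p')^![\Sp^k]\Big)\in\MU_k(V),$$
where $c_1$ is the first Chern class in complex cobordism.

We claim that $\theta(l)\in I$ for large $l$. For such $l$, vanishing on a given subvariety of positive dimension imposes more than $k$ linear conditions on the sections of $\mathcal L_i\otimes\mathcal A^l$. A dimension count, applied to one section at a time, shows that general sections of these $s$ bundles have a common zero scheme $Z$ that is finite over $\overline Q$. By Bertini's theorem, $Z$ is nonsingular of dimension $k$. Hence it is a flat family of local complete intersections over $\overline Q$. Its part over $Q$ is affine, so it embeds in some $Q\times\CC^N$, and its map to $V$ lifts to $M$. We get a morphism $Q\to H_{d,N}$ whose restriction $\varphi$ to $\Sp^k$ is regular and has $b(\varphi)=\theta(l)$. This proves the claim.

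After tensoring with $\mathbb Q$, the formal group law has a logarithm, so $\theta(l)$ is a polynomial in $l$. Since $\MU_k(V)$ is torsion free, some iterated finite difference of $\theta$ vanishes identically. By descending induction, $\theta(l)\in I$ for all $l$. In particular, $I$ contains
$$\theta(0)=\big\langle p_*(D_1\cdots D_s),[\Sp^k]\big\rangle\,[W,\omega],$$
where $D_i$ is a divisor of $\mathcal L_i$ and the bracket denotes the intersection number.

The closure of $\{z_0=1,\ z_1=iz_2,\ \dots,\ z_{k-1}=iz_k\}$ is a $j$-dimensional subvariety of $\overline Q$ that meets $\Sp^k$ transversally in one point. By Theorem \ref{kv}, the above intersection numbers therefore generate $\Z$. Thus $[W,\omega]\in I$.
\medskip

\noindent\emph{Step 3.} Conclusion.

By Step 2 and Lemma \ref{rank}, $b$ is a surjection between free abelian groups of the same finite rank, so it is injective. Let $f:\Sp^k\to M$ be continuous; after a homotopy, it takes the value $y_0$. Choose a regular map $\varphi$ with $b(\varphi)=b(\widehat f)$. Then suitable stabilizations of $\varphi$ and $\widehat f$ are homotopic in some $H_{d,N}$. By Lemma \ref{hilb} and Theorem \ref{ban}(i), the stabilization of $\widehat f$ is a uniform limit of regular maps. Lemma \ref{trace} completes the proof.
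\end{proof}

\section{Families of polynomial loops}\label{s3}

In this section $K\subset SU(n)$ is a compact connected and simply connected Lie group, $G\subset SL(n,\CC)$ is its complexification, and $\Omega G$ is the space of continuous maps $(\Sp^1,1)\to(G,1)$, where $\Sp^1\subset\CC$.

\begin{definition}
Let $X$ be a sphere or a ball. A \emph{polynomial family} over $X$ is a map $\gamma:X\times\CC^*\to G$ whose entries lie in $A(X)[z,z^{-1}]$ and which satisfies $\gamma(x,1)=1$. We also regard it as a continuous map $X\to\Omega G$. It is \emph{unitary} if $\gamma(X\times\Sp^1)\subset K$.
\end{definition}

\begin{theorem}\label{loops}
Let $k\geq1$.
\begin{enumerate}
\item[(i)] Every continuous map $\Sp^k\to\Omega G$ is homotopic to a polynomial family.
\item[(ii)] Every continuous map $\B^k\to\Omega G$ whose restriction to $\Sp^{k-1}$ is a polynomial family is homotopic, relative to $\Sp^{k-1}$, to a polynomial family.
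\end{enumerate}
\end{theorem}

The spaces of polynomial loops of bounded degree are singular, so Section \ref{s2} does not apply to them directly. The first of the two lemmas below supplies a nonsingular substitute.

\begin{lemma}\label{model}
Let $k\geq1$ and let $\gamma$ be a polynomial family over a sphere $S$. There exist a cellular variety $V$, an affine model $M$ of $V$, and a morphism $\mu:M\times\CC^*\to G$ with $\mu(\cdot,1)=1$, such that the following hold:
\begin{enumerate}
\item[(1)] the induced map $M\to\Omega G$ is bijective on $\pi_i$ for $i\leq k+1$,
\item[(2)] $\MU_k(V)$ is generated by morphisms from nonsingular projective varieties,
\item[(3)] $\gamma(x,z)=g_-(x,z)\,\mu(\psi(x),z)\,g_+(x,z)$, where $\psi:S\to M$ is regular and $g_+$, $g_-$ are polynomial families with entries in $A(S)[z]$ and $A(S)[z^{-1}]$, respectively.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the stack of principal $G$-bundles on $\PP^1$ trivialized at $z=1$. We recall its standard properties; see \cite{AB,Te} and \cite[Chapter 8]{PS}. It is smooth and connected, and clutching functions identify its homotopy type with $\Omega G$. It is stratified by the isomorphism type of the bundle, and only finitely many strata have codimension below a given bound. The automorphism group of any bundle acts on the fibre at $1$ through a parabolic subgroup of $G$.

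The affine Grassmannian $\mathrm{Gr}$ parametrizes bundles trivialized on $\PP^1\setminus\{0\}$, and the map $\mathrm{Gr}\to\mathcal B$ is a homotopy equivalence. The family $\gamma$, used as a transition function, defines a map $\operatorname{Spec}A(S)\to\mathcal B$.

Let $\mathcal U\subset\mathcal B$ be the open union of the strata of codimension at most $c$. Take $c>k+1$ so large that $\mathcal U$ contains the image of $\operatorname{Spec}A(S)$ and the images of all Schubert varieties in $\mathrm{Gr}$ of dimension at most $k$. Let $V$ parametrize bundles in $\mathcal U$ together with an extension of the trivialization to the subscheme $(z-1)^N=0$. For large $N$, this is a nonsingular quasi-projective variety \cite[Lemma 3.1]{Va}.

Put $J=G(\CC[z]/(z-1)^N)$. Then $V\to\mathcal U$ is a torsor under the unipotent group $\ker(J\to G)$, so it is a homotopy equivalence. The group $J$ has finitely many orbits on $V$, and each stabilizer maps onto a parabolic subgroup of $G$. By the Bruhat decomposition, the preimage in $J$ of a maximal unipotent subgroup of $G$ also has finitely many orbits. This preimage is unipotent, so its orbits are affine spaces. Hence $V$ is cellular. Let $M$ be an affine model of $V$.

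Restrict the universal bundle to $M\times(\PP^1\setminus\{\infty\})$. The restriction is trivial along $M\times\{1\}$. It is therefore generically trivial by \cite{RR}, Zariski locally trivial by \cite{CO}, and pulled back from $M$ by \cite[\S3.3]{AHW}. So it is trivial. The same applies to $M\times(\PP^1\setminus\{0\})$. Normalize both trivializations at $z=1$ and let $\mu$ be the transition function.

Property (1) holds because the complement of $\mathcal U$ has complex codimension greater than $k+1$. In particular, $\MU_k(V)\cong\MU_k(\mathrm{Gr})$. The Schubert cells give a cell decomposition of $\mathrm{Gr}$ with cells of even dimension, so resolutions of the Schubert varieties generate $\MU_*(\mathrm{Gr})$ over $\MU_*$. Those of dimension at most $k$ map to $V$, since their bundles come with trivializations near $z=1$. By Milnor's theorem, $\MU_*$ is additively generated by nonsingular projective varieties. This proves (2).

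Finally, $\operatorname{Spec}A(S)$ is affine, so its map to $\mathcal U$ lifts to $V$ and then to $M$. This gives a regular map $\psi:S\to M$. The transition functions $\gamma$ and $\mu(\psi(\cdot),\cdot)$ define isomorphic bundles over $\PP^1_{A(S)}$, compatibly with the trivializations at $1$. This is (3).
\end{proof}

The second lemma uses Quillen's patching argument \cite{Qu}.

\begin{lemma}\label{ext}
Let $k\geq1$. Every $g\in G(A(\Sp^{k-1})[t])$ with $g(x,0)=1$ extends to an element of $G(A(\B^k)[t])$ with the same property.
\end{lemma}
\begin{proof}
Take distinct points $x_1,x_2\in\Sp^{k-1}$. For $x\in\R^k\setminus\{x_i\}$, let $\rho_i(x)$ be the second point of intersection of the sphere with the line through $x_i$ and $x$. The map $\rho_i$ is regular and is the identity on $\Sp^{k-1}\setminus\{x_i\}$. Put $g_i(x,t)=g(\rho_i(x),t)$. The matrices
$$g_1(x,s)-1,\qquad g_2(x,s+t)g_2(x,t)^{-1}-1$$
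are polynomials in $s,t$ divisible by $s$. Their coefficients have common denominators $h_1$ and $h_2$, respectively, where $h_i$ is a real polynomial with zero set $\{x_i\}$. Put $c_i=h_i^2/(h_1^2+h_2^2)$, so that $c_1+c_2=1$. Both factors of
$$\big[g_2(x,c_2t+c_1t)\,g_2(x,c_1t)^{-1}\big]\cdot g_1(x,c_1t)$$
have coefficients that are regular on all of $\R^k$. The first factor equals $1$ at $x_2$ and the second equals $1$ at $x_1$. The product is the required extension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loops}]
For (i), apply Lemma \ref{model} to the constant family. By (1), the given map factors through $M$ up to homotopy. By (2) and Theorem \ref{cell}, the map to $M$ can be taken to be a regular map $\psi$. Then $\mu(\psi(x),z)$ is the desired family.

For (ii), let $c:\B^k\to\Omega G$ be the given map and apply Lemma \ref{model} to $\gamma=c|_{\Sp^{k-1}}$. Extend $g_\pm$ over $\B^k$ by Lemma \ref{ext}, with $t=z^{\pm1}-1$. By (1) and (3), the map $g_-^{-1}cg_+^{-1}$ is homotopic, relative to $\Sp^{k-1}$, to $\mu(\Psi(x),z)$ for a continuous extension $\Psi:\B^k\to M$ of $\psi$. By Theorem \ref{ban}(ii), we may take $\Psi$ to be regular. Then $g_-\,\mu(\Psi(x),z)\,g_+$ is the desired family.
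\end{proof}

The polar decomposition $G\to K$ involves square roots. Its analogue for based polynomial loops does not, as we now check.

\begin{lemma}\label{unit}
Let $L\subset K$ be a closed connected subgroup with complexification $L_\CC\subset G$. Let $\gamma$ be a polynomial family over $\B^k$ that takes values in $L_\CC$ over $\Sp^{k-1}$. Then $\gamma$ is homotopic to a unitary polynomial family as a map $(\B^k,\Sp^{k-1})\to(\Omega G,\Omega L_\CC)$.
\end{lemma}
\begin{proof}
By \cite[\S\S8.1, 8.6]{PS}, each loop $\gamma_x=\gamma(x,\cdot)$ has a unique factorization $\gamma_x=\ell_xb_x$, where $\ell_x$ is a based loop in $K$ and $b_x$ extends to a holomorphic map from the unit disc to $G$. The same theorem for $L$, together with uniqueness, shows that $\ell_x$ lies in $L$ and $b_x$ lies in $L_\CC$ when $x\in\Sp^{k-1}$.

We recall from \cite[\S8.3]{PS} how $\ell_x$ is computed. Give $\CC^n[z,z^{-1}]$ the $L^2$ inner product of the circle. Put $P=\CC^n[z]$ and $W_x=\gamma_xP$, and let $E_x$ be the orthogonal complement of $zW_x$ in $W_x$. Evaluation at $z=1$ is an isomorphism $E_x\to\CC^n$, and the columns of $\ell_x$ are the preimages of the standard basis vectors.

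There is an integer $d$ with $z^dP\subset W_x\subset z^{-d}P$ for all $x$. So $E_x$ can be computed in the finite-dimensional Hermitian space $z^{-d}P/z^{d+1}P$. The images of $W_x$ and $zW_x$ in this space are spanned by vectors that depend regularly on $x$. Their dimensions are constant, because $\det\gamma_x=1$. Hence the orthogonal projections onto them depend regularly on $x$, and so do $E_x$ and $\ell_x$. Thus $\ell$ is a unitary polynomial family. The formula
$$\ell_x(z)\,b_x(tz)\,b_x(t)^{-1},\qquad 0\leq t\leq1,$$
gives a homotopy of maps of pairs from $\ell$ to $\gamma$.
\end{proof}

\section{Maps to homogeneous spaces}\label{s4}

Let $Y$ be a homogeneous space for a group $\Gamma$, let $y_0\in Y$, and let $m\geq2$. We write
$$\Sp^m=\{(x,a)\in\R^{m-1}\times\CC:\ a\bar a=r(x)\},\qquad r(x)=1-|x|^2,$$
with base point $s_0=(0,1)$, and we put $\Sigma=\{a=0\}\subset\Sp^m$.

A continuous map $F:\B^{m-1}\times\Sp^1\to Y$ that equals $y_0$ on $\Sp^{m-2}\times\Sp^1$ and on $\B^{m-1}\times\{1\}$ defines a class $[F]\in\pi_m(Y,y_0)$. For a positive integer $\nu$, put
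\begin{equation}\label{deg}
F_\nu(x,a)=F\big(x,(a/|a|)^\nu\big)\ \text{ off }\Sigma,\qquad F_\nu=y_0\ \text{ on }\Sigma.
\end{equation}
With a suitable choice of orientations, the map $F_\nu:\Sp^m\to Y$ represents $\nu[F]$.

\begin{lemma}\label{rep}
Let $\alpha\in\pi_m(Y,y_0)$. There exist groups $L\subset K$ as in Lemma \ref{unit}, a continuous homomorphism $K\to\Gamma$ under which $L$ fixes $y_0$, and a unitary polynomial family $\ell$ over $\B^{m-1}$ with values in $L_\CC$ over $\Sp^{m-2}$, such that $F(x,z)=\ell(x,z)\cdot y_0$ satisfies $[F]=\alpha$.
\end{lemma}
\begin{proof}
The group $\Gamma$ and the stabilizer of $y_0$ are Lie groups with finitely many components. Choose maximal compact subgroups $K_1\supset K_0$ in them. Then $K_1/K_0\to Y$ is a weak homotopy equivalence. Let $K$ be the universal cover of the commutator subgroup of the identity component of $K_1$, and let $L$ be the identity component of the stabilizer of $y_0$ in $K$. The component of $K_1/K_0$ containing $y_0$ fibres over a torus with fibre $K\cdot y_0$, and $K/L$ is a covering of this fibre. Hence
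$$\pi_m(Y,y_0)\cong\pi_m(K/L)\cong\pi_m(K,L)\cong\pi_{m-1}(\Omega K,\Omega L).$$
So $\alpha$ is represented by a map $c:(\B^{m-1},\Sp^{m-2})\to(\Omega K,\Omega L)$ that sends a base point to the constant loop.

The restriction $c|_{\Sp^{m-2}}$ is homotopic in $\Omega L_\CC$ to a polynomial family. For $m=2$, this holds because every based loop in $L$ is homotopic to a homomorphism $\Sp^1\to L$. For $m\geq3$, apply Theorem \ref{loops}(i) to the universal cover of the commutator subgroup of $L$, which has the same $\pi_{m-1}$ as $L$.

By homotopy extension, Theorem \ref{loops}(ii) and Lemma \ref{unit}, $c$ is homotopic to a unitary polynomial family $\ell$ as a map into $(\Omega G,\Omega L_\CC)$. The polar decomposition retracts this homotopy into $(\Omega K,\Omega L)$. Hence $\ell\cdot y_0$ represents $\alpha$.
\end{proof}

We will use the following observation twice. Suppose that finitely many Laurent polynomials $P(x,z)$ over $A(\B^{m-1})$ have degree at most $d$ in $z^{\pm1}$, and that each equals a constant $P_0$ on $\Sp^{m-2}\times\Sp^1$. Then the coefficients of $P-P_0$ are divisible by $r$. Let $\tau(r)$ be the Taylor polynomial of degree $d$ of $(1-r)^{-1/2}$, and put $\phi(x)=\tau(r(x))\,x$. As $\tau$ has positive coefficients, $\phi$ maps the ball to itself. It is the identity on the boundary, and $r\circ\phi$ is divisible by $r^{d+1}$. Therefore
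\begin{equation}\label{flat}
P(\phi(x),z)=P_0+r(x)^{d+1}\sum_{|j|\leq d}c_j(x)z^j,\qquad c_j\in A(\B^{m-1}).
\end{equation}
Replacing $\ell(x,z)$ by $\ell(\phi(x),z)$ preserves the conclusions of Lemma \ref{rep}.

\begin{proof}[Proof of Theorem \ref{complex}]
Here $\Gamma$ is a complex group. Take $K$, $L$ and $\ell$ from Lemma \ref{rep}. The homomorphism $K\to\Gamma$ extends to $G$ and induces a morphism $G/L_\CC\to Y$. The variety $G/L_\CC$ is affine, because $L_\CC$ is reductive. Embed it as a closed subvariety of $\CC^N$, and let $P(x,z)\in\CC^N$ be the image of $\ell(x,z)$. Then $P$ is a Laurent polynomial that is constant over $\Sp^{m-2}$, so we may assume that it has the form \eqref{flat}.

On $\Sp^m$ we have $r^{d+1}a^j=a^{d+1+j}\bar a^{\,d+1}$. Hence $P(x,a)$ extends across $\Sigma$ to a regular map $\Sp^m\to G/L_\CC$. By \eqref{flat}, the maps $P(x,a|a|^{-t})$, $0\leq t\leq1$, extend across $\Sigma$ to a homotopy, which fixes the image of $s_0$. So the resulting regular map to $Y$ is homotopic to $F_1$, and it represents $\alpha$.
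\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y\subset\R^N$ be an algebraic set, and take $K$, $L$ and $\ell$ from Lemma \ref{rep}. The compact matrix group $K$ is an algebraic set, and its continuous representations are polynomial. So $K$ acts regularly on $Y$.
\medskip

\noindent\emph{Step 1.} The class $2\alpha$ is algebraic.

Write $g\cdot y_0=p(g)/q(g)$, where $p:K\to\R^N$ and $q:K\to(0,\infty)$ are polynomial. Averaging the identity $p(g)=q(g)\,(g\cdot y_0)$ over right translations by $L$, we may assume that $p$ and $q$ are right $L$-invariant. For $|z|=1$, the functions $p(\ell(x,z))$ and $q(\ell(x,z))$ are then Laurent polynomials in $z$ that are constant over $\Sp^{m-2}$. We may assume that they have the form \eqref{flat}.

Now substitute $z=a/\bar a=(a/|a|)^2$. On $\Sp^m$ we have
$$r^{d+1}(a/\bar a)^j=a^{d+1+j}\,\bar a^{\,d+1-j},$$
so both functions extend regularly across $\Sigma$, with the values $p(1)$ and $q(1)>0$. Their quotient is the map $F_2$ of \eqref{deg}. Thus $F_2$ is regular, and it represents $2\alpha$.
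\medskip

\noindent\emph{Step 2.} If $\beta$ is algebraic, so is $\beta+2\alpha$.

Let $f:(\Sp^m,s_0)\to(Y,y_0)$ be a regular representative of $\beta$. Write the action of $K$ on $Y$ as $g\cdot y=P(g,y)/R(g,y)$, where $P$ and $R$ are polynomial and $R>0$. Put $\lambda(x,a)=\ell(x,a/\bar a)$ off $\Sigma$. For large $e$, the expressions $r^eP(\lambda,y)$ and $r^eR(\lambda,y)$ are polynomials in $y$ whose coefficients are regular on all of $\Sp^m$. Set
$$q_0=r^eR(\lambda,y_0),\qquad \delta=rq_0.$$
Then $\delta$ is a nonnegative regular function with zero set $\Sigma$.

Identify $\Sp^m$ with $\R^m\cup\{\infty\}$ by stereographic projection, so that $s_0=0$ and $-s_0=\infty$. For a continuous function $\chi\geq0$ with $\chi(\infty)>0$, define a self-map of $\Sp^m$ by $D_\chi(\xi)=\chi(\xi)\xi$ and $D_\chi(\infty)=\infty$. Such functions form a convex set, so each $D_\chi$ is homotopic to the identity as a based map. The map $D_\delta$ is regular, as one sees at $\infty$ by inversion.

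Put $f'=f\circ D_\delta$. Away from $\infty$, the map $f'-y_0$ is divisible by $\delta$. Hence
$$r^eP(\lambda,f')=q_0(F_2+rv),\qquad r^eR(\lambda,f')=q_0(1+ru),$$
with $u$ and $v$ regular away from $\infty$. It follows that $\lambda\cdot f'=(F_2+rv)/(1+ru)$ extends across $\Sigma$ to a regular map $\Sp^m\to Y$.

It remains to find its class. Consider more generally the maps
$$(x,a)\mapsto\ell\big(x,\psi(a/\bar a)\big)\cdot f\big(D_\chi(x,a)\big),$$
where $\psi$ is a based self-map of $\Sp^1$ and $\chi$ vanishes on $\Sigma$. Since $L$ fixes $y_0$ and $\Sp^1$ is compact, these maps extend by $y_0$ across $\Sigma$, continuously in $(\psi,\chi)$. Deform $\psi$ from the identity to a map that equals $1$ near $1$. The first factor is then $1$ on a small ball $U$ about $\infty$. Next deform $\chi$ from $\delta$ to a function supported in $U$.

The resulting map equals $f\circ D_\chi$ on $U$. Outside $U$ it equals $F(x,\psi(a/\bar a))$, a representative of $2\alpha$ that is constant on $U$ and along a meridian from $s_0$ to $\infty$ on which $a$ is real. Its class is therefore $\beta+2\alpha$.
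\end{proof}

It remains to prove the statement about higher homotopy groups.

\begin{proof}[Proof of Theorem \ref{higher}]
Let $k\geq1$, and let $\varphi:\B^k\times X\to Y$ be a continuous map such that $\varphi(u,\cdot)$ is regular for all $u\in\Sp^{k-1}$. It suffices to deform $\varphi$, relative to $\Sp^{k-1}\times X$, to a map that is regular in $x$ for every $u\in\B^k$.

By \cite[Proposition 2.8]{BK} and its proof, there is a regular map $s:Y\times\R^n\to Y$ such that $s(y,0)=y$ and $s(y,\cdot)$ is a submersion at $0$. The inverse function theorem gives a continuous map $\tau$, defined near the diagonal of $Y\times Y$, with $s(y,\tau(y,y'))=y'$. Define regular maps $s_l:Y\times\R^{ln}\to Y$ by $s_1=s$ and $s_{l+1}(y,v,v')=s(s_l(y,v),v')$.

Fix $u_0\in\Sp^{k-1}$ and put $f=\varphi(u_0,\cdot)$. Subdivide the homotopy $\varphi(u_0+t(u-u_0),x)$ into $l$ small steps and apply $\tau$ to each of them. We obtain a continuous map $v:\B^k\times X\to\R^{ln}$ with
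$$\varphi(u,x)=s_l(f(x),v(u,x)).$$
The Weierstrass theorem and a partition of unity on the open ball give a continuous map $w(u,x)$, defined for $|u|<1$, that is polynomial in $x$ for each $u$ and satisfies $|w(u,x)-v(u,x)|<1-|u|$. It extends continuously by $w=v$ for $|u|=1$. Then
$$s_l\big(f(x),(1-t)v(u,x)+tw(u,x)\big),\qquad 0\leq t\leq1,$$
is the required deformation.
\end{proof}

\end{document}
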